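# The sharp Fatou theorem for Poisson transforms on Riemannian symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z$ be a Riemannian symmetric space of noncompact type and rank $r$. We prove that Poisson transforms of functions in $L(\log L)^{r-1}$ converge admissibly almost everywhere, with no restriction on how the Weyl chamber variable tends to infinity. No larger Orlicz class has this property. The result holds for harmonic functions and for every positive spectral parameter, and the convergence is locally uniform on the complex crown. The main step is a sharp Jessen–Marcinkiewicz–Zygmund inequality for $r$-parameter dilations of nilpotent groups.

## 1. Introduction

We follow the conventions of Gimperlein, Krötz, Roncal and Thangavelu [GKRT]. Let $Z=G/K$, where $G$ is the identity component of the isometry group, and let $o=eK$. Write $g\in\mathbf k(g)\mathbf a(g)\overline N$ for the Iwasawa decomposition $G=KA\overline N$. Let $\alpha_1,\dots,\alpha_r$ be the simple roots of $N$, and let $\rho$ be the half sum of the positive roots with multiplicity. The group $N$ is an open dense subset of the Furstenberg boundary $K/M$.

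Throughout, $\lambda\in\mathfrak a_{\mathbb C}^*$ satisfies $\operatorname{Re}\lambda(\alpha_i^\vee)>0$ for all $i$. Then $\mathbf c(\lambda)=\int_N\mathbf a(y)^{\lambda+\rho}dy$ converges absolutely, and we normalize $dy$ by $\mathbf c(\rho)=1$. The Poisson transform is
$$\mathcal P_\lambda f(g\cdot o)=\int_N f(y)\,\mathbf a(g^{-1}y)^{\lambda+\rho}\,dy .$$
It extends holomorphically to the crown $\Xi$, a $G$-invariant complex neighbourhood of $Z$ [GKRT, §3]. Put $e_\lambda=\mathcal P_\lambda1$, so that $e_\lambda(xa\cdot o)=\mathbf c(\lambda)a^{\rho-\lambda}$ for $x\in N$. The harmonic case is $\lambda=\rho$, where $e_\rho=1$.

The paper [GKRT] describes $\mathcal P_\lambda(L^2(N))$ by a supremum over $A$ of Bergman norms, and recovers $f$ by limits along rays in $A$. We ask for which $f$ the inversion holds pointwise in the whole chamber.

Write $a\to\infty$ if $a^{\alpha_i}\to0$ for every $i$, with no relation between the rates. *Admissible convergence* at $x\in N$ is convergence along $xa\cdot z$ as $a\to\infty$, uniformly for $z$ in compact sets. For a nonempty compact set $\omega\subset\Xi$ put
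$$\mathcal P^*f(x)=\sup_{a\in A,\ z\in\omega}\big|a^{\lambda-\rho}\,\mathcal P_\lambda f(xa\cdot z)\big|,\qquad \Phi_k(t)=t(1+\log^+t)^k .$$

### Previous results

Helgason and Korányi [HK, Ko] treated bounded data, and Lindahl [L] treated $L^p$ for large $p$. Michelson [Mi] considered eigenfunctions. After further work of Stein [St1], Sjögren [Sj] proved admissible convergence of Poisson integrals on every symmetric space for all $p>1$. He also proved restricted convergence, near a ray, for $L^1$.

The exact class for unrestricted convergence was known in two basic cases. It is $L^1$ in rank one [Kn, Ko]. It is $L(\log L)^{r-1}$ for a product of $r$ discs, by the 1935 theorems of Jessen, Marcinkiewicz and Zygmund [JMZ] and Saks [Sa]. The same argument covers products of rank one spaces.

For general spaces, iterating one-parameter maximal functions over the root subgroups costs one logarithm per additional root. For $\mathrm{SL}(r+1,\mathbb R)$ this leads to the exponent $r(r+1)/2-1$. To my knowledge, the sharp class was not known for any irreducible space of rank at least two.

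The Euclidean counterpart is Zygmund's problem on rectangles depending on fewer parameters than the dimension. Córdoba [Co] solved the case of side lengths $s,t,\phi(s,t)$ with $\phi$ monotone. Martikainen [Ma], building on Rey [Re], recently solved the case of one dependent side length in all dimensions. With several dependent side lengths the general conjecture is false [So]. In our setting the translations do not commute, and there may be arbitrarily many dependent side lengths. For such maximal functions, $L^p$ bounds with $p>1$ are due to Christ [C2] and Ricci and Stein [RS2]; see [ST] for triangle buildings.

### New results

**Theorem 1.** Let $Z$ be any Riemannian symmetric space of noncompact type and rank $r$.

(a) There is $C=C(Z,\lambda,\omega)$ such that
$$|\{\mathcal P^*f>t\}|\le C\int_N\Phi_{r-1}(|f|/t)\qquad(t>0).$$

(b) If $\int_N\Phi_{r-1}(|f|)<\infty$, then for almost every $x\in N$,
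$$\lim_{a\to\infty}a^{\lambda-\rho}\,\mathcal P_\lambda f(xa\cdot z)=f(x)\,e_\lambda(z),$$
locally uniformly in $z\in\Xi$.

(c) Let $r\ge2$. Let $\Psi$ be nondecreasing, with $\Psi(0)=0$ and $\Psi(t)=o(t\log^{r-1}t)$ as $t\to\infty$. Then there is $f\in L^1(N)$ with $\int\Psi(|f|)<\infty$ and
$$\limsup_{a\to\infty}|a^{\lambda-\rho}\,\mathcal P_\lambda f(xa\cdot o)|=\infty\quad\text{for almost every }x\in N.$$

(d) For $1<p\le2$, the norm of $\mathcal P^*$ on $L^p(N)$ is comparable to $(p-1)^{-r}$.

Taking $z=\exp(iY)\cdot o$ in (b) gives pointwise inversion on the unipotent tubes of [GKRT]. Here is the classical form of the result.

**Corollary 2.** Let $F\in L(\log L)^{r-1}(K/M)$ and $u(g\cdot o)=\int_KF(k)\mathbf a(g^{-1}k)^{\lambda+\rho}dk$. For almost every $k\in K$,
$$a^{\lambda-\rho}u(ka\cdot z)\longrightarrow F(k)e_\lambda(z)\qquad(a\to\infty),$$
locally uniformly in $z\in\Xi$. For $\lambda=\rho$, and $r,\Psi$ as in (c), admissible convergence fails almost everywhere for some $F\in L^1(K/M)$ with $\int\Psi(|F|)<\infty$.

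Both follow from a theorem on nilpotent groups. Call a simply connected nilpotent Lie group $N$ *$r$-fold stratified* if
$$\mathfrak n=\bigoplus_{0\ne d\in\mathbb Z_{\ge0}^r}\mathfrak n_d,\qquad[\mathfrak n_d,\mathfrak n_{d'}]\subset\mathfrak n_{d+d'},$$
and the spaces $\mathfrak n_{e_1},\dots,\mathfrak n_{e_r}$ are nonzero and generate $\mathfrak n$. Here $e_i$ are the unit vectors of $\mathbb Z^r$. For $m\in\mathbb Z^r$, let $\delta_m$ be the automorphism acting by $2^{-m\cdot d}$ on $\mathfrak n_d$.

Choose a homogeneous basis $Y_1,\dots,Y_D$ of $\mathfrak n$, ordered by total degree, and identify $N$ with $\mathbb R^D$ by exponential coordinates. Put $B=[-1,1]^D$ and $B_m=\delta_mB$. Writing $\langle f\rangle_R$ for the mean of $f$ over $R$, define
$$\mathcal Mf(x)=\sup_{m\in\mathbb Z^r}\langle|f|\rangle_{xB_m}.$$

**Theorem 3.** On every $r$-fold stratified group,
$$|\{\mathcal Mf>t\}|\le C\int_N\Phi_{r-1}(|f|/t)\qquad(t>0).$$

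For example, the Heisenberg group with dilations $(x,y,z)\mapsto(sx,ty,stz)$ has weak type $L\log L$.

### Idea of the proof

At a point $x$, we call a scale *critical* for a generating direction if the averages of $f$ in that direction grow at a fixed power rate below that scale. There are only $O(\log^+f(x))$ critical scales.

If much of the mass of a box lies where one of its $r$ scales is critical, we freeze that scale and use induction on $r$. This costs one logarithm.

Otherwise the mass has almost full dimension along every generating direction. A fixed proportion of it then has almost full dimension in $N$, and averaging over just $r$ subgroups smooths it into $L^2$. Such boxes are therefore controlled by a composition of only $r$ Hardy–Littlewood operators.

The smoothing step uses Christ's method of refinements [C3] and the iterated $T^*T$ argument of [C1, RS1]. Shifted maximal functions control the tails of the Poisson kernel, an idea from [Sj].

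## 2. Preliminaries

In §§2–5, $N$ is $r$-fold stratified. Haar measure is Lebesgue measure, $B=B^{-1}$, and $|B_m|=2^{-Q\cdot m}|B|$, where $Q$ has positive integer entries. Put $\mathbf 1=(1,\dots,1)$. Every bounded set lies in some $B_{-j\mathbf1}$.

Each $\Phi_k$ is convex, vanishes at $0$, and satisfies $\Phi_k(2t)\le C\Phi_k(t)$. An operator $T$ has *weak type $\Phi_k$* if $|\{Tf>t\}|\le C\int\Phi_k(|f|/t)$ for all $f$ and $t>0$. The three lemmas in this section are standard.

For $Y\in\{Y_1,\dots,Y_D\}$ and a bounded interval $J$, put
$$\mathsf M_{Y,J}f(x)=\sup_{j\in\mathbb Z}\frac1{|J|}\int_J|f(x\exp 2^jtY)|\,dt .$$

**Lemma 4.** If $J\subset[-\tau|J|,\tau|J|]$, then $\|\mathsf M_{Y,J}\|_{L^2\to L^2}\le C\log(2+\tau)$.

*Proof.* By Fubini's theorem along the cosets $x\exp\mathbb RY$, it suffices to work on $\mathbb R$. There this is the shifted maximal inequality [St2, Ch. II], whose proof we recall.

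Let $\varphi\ge\chi_J/|J|$ be a bump function adapted to $J$, and put $\varphi_j(t)=2^{-j}\varphi(2^{-j}t)$. The integral $\int_{|t|>2|u|}|\varphi_j(t-u)-\varphi_j(t)|\,dt$ vanishes if $2^j(1+\tau)|J|<|u|$. It is always at most $C\min(1,|u|/(2^j|J|))$. Its sum over $j$ is therefore $O(\log(2+\tau))$. The Calderón–Zygmund decomposition gives weak type $(1,1)$ with this bound, and we interpolate with $L^\infty$. ∎

The map $\kappa(t)=\exp t_1Y_1\cdots\exp t_DY_D$ is polynomial, has a polynomial inverse, and preserves measure. For all $m$,
$$\langle|f|\rangle_{x\delta_m\kappa(J_1\times\dots\times J_D)}\le \mathsf M_{Y_1,J_1}\cdots \mathsf M_{Y_D,J_D}f(x).\tag{1}$$
In particular, $\mathcal M$ is bounded on $L^2(N)$.

Let $U_i=\exp\bigoplus_{k\ge1}\mathfrak n_{ke_i}$. Fix a probability measure $\sigma_i$ with a smooth compactly supported density on $U_i$. Put $\sigma=\sigma_1*\dots*\sigma_r$, which is usually singular on $N$, and define
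$$Sf(x)=\int f(xu)\,d\sigma(u),\qquad S^\sharp f(x)=\sup_{m\in\mathbb Z^r}\int|f(x\delta_mu)|\,d\sigma(u).$$

**Lemma 5.** $S^\sharp$ has weak type $\Phi_{r-1}$.

*Proof.* We argue as in [JMZ]. On $U_i$, the map $\delta_m$ depends only on $m_i$. Hence $S^\sharp\le T_1\cdots T_r$, where $T_if(x)=\sup_j\int|f(x\delta_{je_i}u)|\,d\sigma_i(u)$.

The Hardy–Littlewood theorem on homogeneous groups [FS], applied on each coset $xU_i$, shows that $T_i$ has weak type $(1,1)$. Since $T_i$ is also a contraction on $L^\infty$,
$$|\{T_if>s\}|\le Cs^{-1}\int_{|f|>s/2}|f|.$$
Integrating in $s$ gives, for $k\geq0$ and $c>0$,
$$\int_{T_if>c}\Phi_k(T_if)\le C_{k,c}\int_{|f|>c/2}\Phi_{k+1}(|f|).$$
Apply the first inequality to $T_1$ with $s=1$, and the second to $T_2,\dots,T_r$. ∎

**Lemma 6** (compare [RS1]). Let $P:\mathbb R^k\to\mathbb R^D$ be a polynomial map of rank $D$ at some point. There is $\gamma\in(0,1]$ with the following property. If $0\le\varphi\in C_c^\infty(\mathbb R^k)$ and $\nu=P_*(\varphi\,dt)$, then for every $R\ge1$,
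$$\nu=\nu'+w\,dx,\qquad\|\nu'\|\le CR^{-\gamma},\qquad\|w\|_{C^1}\le CR,$$
with both parts supported in $P(\operatorname{supp}\varphi)$. Moreover, $\nu$ has a density in $L^p$ for $1\le p<1+\gamma$.

*Proof.* Let $\Delta\not\equiv0$ be a $D\times D$ minor of $dP$. The sublevel set estimate for polynomials gives $\beta>0$ such that $|\{|\Delta|\le2s\}\cap\operatorname{supp}\varphi|\le Cs^\beta$ for $0<s\le1$.

Choose a smooth function $0\le\zeta\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\nu'$ be the image of $\varphi\,\zeta(\Delta/s)\,dt$. Then $\|\nu'\|\le Cs^\beta$.

By Cramer's rule, there are polynomial vector fields $V_j$ with $(\partial_jF)\circ P=\Delta^{-1}V_j(F\circ P)$ for smooth $F$. Integrating by parts $D+2$ times bounds the Fourier transform of $\nu-\nu'$ by $Cs^{-2D-4}(1+|\xi|)^{-D-2}$. Choosing $s^{-2D-4}=R$ gives the decomposition.

Finally, optimizing $\nu(E)\le C(R^{-\gamma}+R|E|)$ in $R$ gives $\nu(E)\le C|E|^{\gamma/(1+\gamma)}$. So $\nu$ has a compactly supported density in weak $L^{1+\gamma}$. ∎

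## 3. The smoothing step

Let $\mathcal X$ be the set of basis vectors $Y_j$ lying in $\mathfrak n_{e_1}\cup\dots\cup\mathfrak n_{e_r}$. For $X\in\mathcal X$, call the cosets $x\exp\mathbb RX$ *$X$-lines*, and put
$$E_s^Xf(x)=\frac1{2s}\int_{-s}^sf(x\exp tX)\,dt,\qquad\Pi^Xf(x)=\int_{\mathbb R}f(x\exp tX)\,dt .$$
Let $B^*=B(\operatorname{supp}\sigma)^{-1}$. If $g$ vanishes off $B$, then $Sg$ vanishes off $B^*$.

**Proposition 7.** There is $\varepsilon>0$, depending only on the graded group $N$ and the basis, with the following property. For each $C_0\ge1$ there is $c_0>0$ such that $|\{Sg>c_0\}|\ge c_0$ whenever $g,W\ge0$ are Borel functions, $g$ vanishes off $B$,
$$C_0^{-1}\le\int g\le C_0,\qquad\int W\le C_0,$$
and
$$E_s^Xg\le s^{-\varepsilon}\,\Pi^XW\qquad(X\in\mathcal X,\ 0<s\le1).\tag{2}$$

*Proof.* **Step 0: choice of $\varepsilon$.** The subgroups $\exp\mathbb RX$, $X\in\mathcal X$, generate $N$. There are only countably many words in $\mathcal X$. By Sard's theorem, there is a word $X_1,\dots,X_\ell$ for which
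$$P(t)=\exp t_\ell X_\ell\cdots\exp t_1X_1$$
has rank $D$ somewhere.

By Lemma 6, the image under $P$ of Lebesgue measure on $[-3,3]^\ell$ lies in $L^p$ for some $p>1$. By Young's inequality, some convolution power of it is bounded. After repeating the word, we may thus assume that
$$E_3^{X_\ell}\cdots E_3^{X_1}:L^1(N)\to L^\infty(N)\quad\text{is bounded.}\tag{3}$$

Let $S^*$ be the adjoint of $S$ on $L^2$. Then $(S^*S)^\ell f(x)=\int f(xy)\,d\nu(y)$, where $\nu$ is the image of a smooth compactly supported density under a product map with $2r\ell$ factors from the groups $U_i$. This polynomial map restricts to $P$ on a linear subspace, so Lemma 6 applies to it. Let $\gamma$ be the resulting exponent, and put
$$\varepsilon=\gamma/(8\ell^2).$$
From now on, constants may depend on $C_0$.

**Step 1: refinement.** Put $\eta=(2\ell C_0^2)^{-1}$ and $g_0=g$. For $1\le j\le\ell$, obtain $g_j$ from $g_{j-1}$ by setting it to zero on every $X_j$-line on which $\Pi^{X_j}g_{j-1}<\eta\,\Pi^{X_j}W$. By Fubini's theorem, each step removes mass at most $\eta C_0$. Thus $h=g_\ell\le g$ satisfies
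$$\int h\ge(2C_0)^{-1}.\tag{4}$$
We also have
$$E_s^{X_j}g_j\le6\eta^{-1}s^{-\varepsilon}E_3^{X_j}g_{j-1}\qquad(0<s\le1).\tag{5}$$
Indeed, suppose the left side is nonzero at $x$. Then the line through $x$ was retained, and $x\exp tX_j\in B$ for some $|t|\le1$. The $X_j$-coordinate is additive on $N$, so this line meets $B$ only for $|t|\le3$. Hence
$$\eta\,\Pi^{X_j}W(x)\le\Pi^{X_j}g_{j-1}(x)=6E_3^{X_j}g_{j-1}(x),$$
and (5) follows from (2).

**Step 2: $h$ has almost full dimension.** Let $O_s$ be the Euclidean ball of radius $s$ about the identity, and put $L_su(x)=\langle u\rangle_{O_sx}$. The operator $L_s$ averages on the left, so it commutes with every $E_t^X$.

There is $b\ge1$ such that
$$O_sx\subset O_{bs}\,x\exp tX\qquad(x\in O_1B,\ |t|\le s\le1,\ X\in\mathcal X).$$
Consequently, $L_su\le CL_{bs}E_s^Xu$ for every $u\ge0$ vanishing off $B$. Together with (5), this gives
$$L_sg_j\le Cs^{-\varepsilon}E_3^{X_j}L_{bs}g_{j-1}.$$
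Iterating and using (3), we obtain $\|L_sh\|_\infty\le Cs^{-\ell\varepsilon}$ for $s\le b^{-\ell}$. Since $\|L_sh\|_1\le C_0$, we also have
$$\|L_sh\|_2\le Cs^{-\ell\varepsilon}\qquad(s\le b^{-\ell}).\tag{6}$$

**Step 3: $Sh$ is bounded in $L^2$.** Fix $k_0$ with $2^{-k_0}\le b^{-\ell}$. In $L^1$ we have
$$h=L_{2^{-k_0}}h+\sum_{k\ge k_0}u_k,\qquad u_k=L_{2^{-k-1}}h-L_{2^{-k}}h .$$
The functions $u_k$ are supported in a fixed ball, and $\|u_k\|_2\le C2^{\ell\varepsilon k}$ by (6). If $F$ is Lipschitz on that ball, moving the averages onto $F$ gives $|\int u_kF|\le C2^{-k}\operatorname{Lip}(F)$.

Decompose $\nu$ by Lemma 6 with $R=2^{k/2}$. Then
$$(S^*S)^\ell u_k(x)=\int u_k(xy)\,d\nu'(y)+\int u_k(y)\,w(x^{-1}y)\,dy .$$
The first term has $L^2$ norm at most $C2^{(\ell\varepsilon-\gamma/2)k}$. The second is $O(2^{-k/2})$ and is supported in a fixed compact set, so it satisfies the same bound. By the spectral theorem and Hölder's inequality,
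$$\|Su_k\|_2\le\|(S^*S)^\ell u_k\|_2^{1/(2\ell)}\,\|u_k\|_2^{1-1/(2\ell)}\le C2^{(\ell\varepsilon-\gamma/(4\ell))k}=C2^{-\gamma k/(8\ell)}.$$
Summing over $k$ gives $\|Sh\|_2\le C$.

Finally, (4) and the Cauchy–Schwarz inequality give, for every $c>0$,
$$(2C_0)^{-1}\le\int Sh\le c|B^*|+C|\{Sh>c\}|^{1/2}.$$
Take $c$ small and use $Sg\ge Sh$. ∎

## 4. Proof of Theorem 3

For $\emptyset\ne I\subset\{1,\dots,r\}$ and $\mu\in\mathbb Z^r$, let $\mathcal M_{I,\mu}$ be defined like $\mathcal M$, but with $m$ restricted to $\mu+\mathbb Z^I$. Thus the scales outside $I$ are frozen.

**Lemma 8.** Suppose Theorem 3 holds for all $|I|$-fold stratified groups. Then $\mathcal M_{I,\mu}$ has weak type $\Phi_{|I|-1}$, uniformly in $\mu$.

*Proof.* Conjugating by $\delta_\mu$, we may assume $\mu=0$. Let $d_I$ be the restriction of $d$ to $I$, and put
$$\mathfrak u=\bigoplus_{d_I=0}\mathfrak n_d,\qquad\mathfrak n'=\bigoplus_{d_I\ne0}\mathfrak n_d .$$
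Grade the ideal $\mathfrak n'$ by $d_I$. Let $\mathfrak h\subset\mathfrak n'$ be the subalgebra generated by its components of degrees $e_i$, $i\in I$. These components are $\mathfrak u$-invariant, so $\mathfrak u+\mathfrak h$ is a subalgebra. It contains the generators of $\mathfrak n$, and therefore $\mathfrak h=\mathfrak n'$. So $N'=\exp\mathfrak n'$ is $|I|$-fold stratified.

With $U=\exp\mathfrak u$ we have $N=N'U$, and Haar measure is the product measure. Choose compact neighbourhoods $B'\subset N'$ and $B''\subset U$ of the identity with $B\subset B'B''$. Let $\tilde f(x)$ be the mean of $|f(xu)|$ over $u\in B''$. For $m\in\mathbb Z^I$, the map $\delta_m$ fixes $U$ pointwise, so
$$\langle|f|\rangle_{xB_m}\le C\int_{B'}\tilde f(x\delta_mv)\,dv .$$
Apply Theorem 3 on each coset of $N'$ and integrate over the cosets. By Jensen's inequality, $\int\Phi_{|I|-1}(\tilde f/t)\le\int\Phi_{|I|-1}(|f|/t)$. ∎

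We prove Theorem 3 by induction on $r$. For $r=1$ it is the Hardy–Littlewood theorem [FS]. Let $r\ge2$.

By homogeneity we may take $t=1$. We may also assume $0\le f\in C_c(N)$. Indeed, monotone convergence reduces the claim to bounded $f\ge0$ of compact support. Such an $f$ is an almost everywhere limit of uniformly bounded continuous functions $f_n\ge0$ supported in a fixed compact set. Then $\mathcal Mf\le\liminf\mathcal Mf_n$, and Fatou's lemma applies.

### Critical scales

Let $\varepsilon$ be given by Proposition 7. For $X\in\mathcal X$ and $j\in\mathbb Z$, define the Borel function
$$\theta_j^X(x)=\max\Big\{1,\ \inf_{0<s\le2^{-j}}E_s^Xf(x)\Big\}.$$
It is nondecreasing in $j$. Since $f$ is continuous, $1\le\theta_j^X(x)\le\max\{1,f(x)\}$. Call $j$ *$X$-critical at $x$* if
$$\theta^X_{j+k}(x)>2^{\varepsilon k}\theta_j^X(x)\quad\text{for some integer }k\ge1 .$$
We claim that
$$\#\{j: j\text{ is $X$-critical at }x\}\le\varepsilon^{-1}\log_2^+f(x).\tag{7}$$
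Given a finite set of critical scales, take its least element $j_1$ and a corresponding $k_1$. Then take its least element $j_2\ge j_1+k_1$, and continue. The disjoint intervals $[j_n,j_n+k_n)$ cover the set. Monotonicity of $\theta^X_j$ gives $2^{\varepsilon\sum k_n}\le\max\{1,f(x)\}$, which proves (7).

Let $f_{X,j}$ equal $f$ at the points where $j$ is $X$-critical, and $0$ elsewhere. By (7),
$$\sum_{j\in\mathbb Z}\int\Phi_{r-2}(f_{X,j})\le C\int\Phi_{r-1}(f).\tag{8}$$

### The dichotomy

Suppose $\mathcal Mf(x)>1$. Since $f$ is integrable, we can choose $m$ with
$$\langle f\rangle_{xB_m}>1,\qquad\langle f\rangle_{xB_{m-j\mathbf1}}\le1\quad\text{for all }j\ge1.\tag{9}$$
For $X\in\mathcal X$, let $i(X)$ be the index with $X\in\mathfrak n_{e_{i(X)}}$. Put $q=\#\mathcal X$.

**Case 1: $\langle f_{X,m_{i(X)}}\rangle_{xB_m}>1/(2q)$ for some $X$.**

Put $i=i(X)$ and $I=\{1,\dots,r\}\setminus\{i\}$. Then
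$$x\in\bigcup_{j\in\mathbb Z}\{\mathcal M_{I,je_i}f_{X,j}>1/(2q)\}.$$
By the induction hypothesis, Lemma 8 and (8), this union has measure at most $C\int\Phi_{r-1}(f)$. There are only $q$ choices of $X$.

**Case 2: no such $X$ exists.**

Put $F(y)=f(x\delta_my)$. Let $\mathcal G$ be the set of $y\in B$ such that, for every $X\in\mathcal X$, the scale $m_{i(X)}$ is not $X$-critical at $x\delta_my$. Define
$$g=F\chi_{\mathcal G},\qquad W_0=(1+F)\chi_{BB}.$$
By (9) and the assumption of this case,
$$|B|/2\le\int g\le\int W_0\le C,$$
where $C$ does not depend on $f$, $x$ or $m$. We verify (2) with $W=6W_0$.

Fix $X\in\mathcal X$ and $0<s\le1$, and choose $k\ge0$ with $2^{-k-1}<s\le2^{-k}$. For $y\in\mathcal G$, noncriticality gives, after rescaling,
$$\inf_{0<s'\le2^{-k}}E_{s'}^XF(y)\le2^{\varepsilon k}\max\{1,E_1^XF(y)\}<s^{-\varepsilon}\,\Pi^XW_0(y).$$
The last inequality holds because $\Pi^XW_0(y)\ge2+2E_1^XF(y)$. So $y$ is the centre of an open interval in its $X$-line, of radius less than $2s$, on which $F$ has mean at most $s^{-\varepsilon}\Pi^XW_0$. Note that $\Pi^XW_0$ is constant on the line.

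Now let $J$ be any interval of radius $s$ in an $X$-line. Every compact subset of $J\cap\mathcal G$ is covered by finitely many of the intervals just found. A minimal subcover has overlap at most two and lies in the concentric interval of radius $3s$. By inner regularity,
$$\int_Jg\le12s\cdot s^{-\varepsilon}\,\Pi^XW_0 .$$
This is (2).

By Proposition 7, $Sg>c_0$ on a subset of $B^*$ of measure at least $c_0$, where $c_0$ is independent of $f$, $x$ and $m$. Moreover,
$$Sg(y)\le SF(y)\le S^\sharp f(x\delta_my).$$
So the set $\Omega=\{S^\sharp f>c_0\}$ fills a fixed proportion of $x\delta_mB^*$, and hence $\mathcal M\chi_\Omega(x)\ge c>0$. By the $L^2$ bound for $\mathcal M$ and Lemma 5,
$$|\{\mathcal M\chi_\Omega\ge c\}|\le C|\Omega|\le C\int\Phi_{r-1}(f).$$

The two cases cover $\{\mathcal Mf>1\}$. This proves Theorem 3, and Lemma 8 now holds unconditionally. ∎

## 5. Kernels with tails

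In higher rank, Poisson kernels can decay slowly along algebraic subvarieties. We therefore dominate them by shifted boxes.

**Proposition 9.** Let $H\ge0$ be continuous on $N$, and suppose that
$$H(uy)\le CH(y)\quad(u\in B,\ y\in N),\qquad\int_N H(y)\log^{2D+1}(2+|y|)\,dy<\infty .$$
Then for each nonempty $I\subset\{1,\dots,r\}$, the operator
$$\mathcal M^H_If(x)=\sup_{m\in\mathbb Z^I}\int_N|f(x\delta_my)|\,H(y)\,dy$$
has weak type $\Phi_{|I|-1}$.

*Proof.* Write $\Phi=\Phi_{|I|-1}$ and assume $f\ge0$. For $k\ge1$, let $\Sigma_k=\{2^{k-1}\le1+|y|<2^k\}$, and let $\Sigma_k'$ be its closed Euclidean $1$-neighbourhood. The group law is polynomial, so there is an integer $b\ge1$ such that $V_k=B_{bk\mathbf1}$ satisfies
$$yuy^{-1}\in B,\qquad|yu-y|\le1\qquad(y\in\Sigma_k,\ u\in V_k).$$
If $y=vu\in\Sigma_k$ with $u\in V_k$, then $v\in\Sigma'_k$. Also $y=(yuy^{-1})v$, so $H(y)\le CH(v)$. Substituting $y=vu$ and averaging over $u\in V_k$ gives
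$$\mathcal M_I^Hf\le C\sum_{k\ge1}\int_{\Sigma_k'}H(v)\,R_{k,v}f\,dv,\qquad R_{k,v}f(x)=\sup_{m\in\mathbb Z^I}\langle f\rangle_{x\delta_m(vV_k)}.\tag{10}$$
We need two estimates, both uniform in $v\in\Sigma'_k$.

First, $vV_k\subset B_{-b'k\mathbf1}$ for a fixed integer $b'$. Hence $R_{k,v}f\le2^{Ck}\mathcal M_{I,-b'k\mathbf1}f$. Put
$$\mathcal E=\bigcup_{k\ge1}\{\mathcal M_{I,-b'k\mathbf1}f>2^k\}.$$
Lemma 8 and the inequality $\Phi(f/t)\le\Phi(f)/t$ for $t\ge1$ give
$$|\mathcal E|\le C\int\Phi(f),\qquad R_{k,v}f\le2^{Ck}\ \text{ off }\mathcal E.\tag{11}$$

Second, suppose $R_{k,v}f(x)>t$. Then $f$ has mean greater than $t$ on some box $x\delta_m(vV_k)$. For each point $x'$ of this box, the box is contained in $x'\delta_{m+bk\mathbf1}(BB)$. Fix $j$ with $BB\subset B_{-j\mathbf1}$. It follows that
$$x\delta_m(vV_k)\subset\Omega:=\{\mathcal M_{I,(bk-j)\mathbf1}f>ct\}.$$
Since $\kappa$, $\kappa^{-1}$ and the group law are polynomial, $vV_k$ contains a set $\kappa(J_1\times\dots\times J_D)$ with $|J_n|\ge2^{-Ck}$ and $J_n\subset[-2^{Ck},2^{Ck}]$. By (1), $\mathsf M_{Y_1,J_1}\cdots\mathsf M_{Y_D,J_D}\chi_\Omega(x)\ge1$. Lemmas 4 and 8 now give
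$$|\{R_{k,v}f>t\}|\le Ck^{2D}|\Omega|\le\frac{Ck^{2D}}t\int\Phi(f)\qquad(t\ge1).\tag{12}$$

Integrating (12) over $1\le t\le2^{Ck}$ and using (11), we obtain
$$\int_{N\setminus\mathcal E}(R_{k,v}f-1)_+\le Ck^{2D+1}\int\Phi(f).$$
Insert $R_{k,v}f\le1+(R_{k,v}f-1)_+$ into (10). The moment condition on $H$ gives a constant $C_1$ with
$$\int_{N\setminus\mathcal E}(\mathcal M_I^Hf-C_1)_+\le C\int\Phi(f).$$
Thus $|\{\mathcal M_I^Hf>C_1+1\}|\le C\int\Phi(f)$. Homogeneity completes the proof. ∎

## 6. The Fatou theorem

Return to $Z=G/K$. Put $\mathfrak n_d=\mathfrak g^{d_1\alpha_1+\dots+d_r\alpha_r}$. The simple root spaces generate $\mathfrak n$, so $N$ is $r$-fold stratified. We have $\delta_my=a_mya_m^{-1}$, where $a_m\in A$ is defined by $a_m^{\alpha_i}=2^{-m_i}$.

### The kernel

The function $H_\lambda(g\cdot o,y)=\mathbf a(g^{-1}y)^{\lambda+\rho}$ extends to a continuous, nowhere vanishing function on $\Xi\times G$, holomorphic in the first variable. This is the holomorphic extension of the Iwasawa projection; see [GKRT, §3]. For $g,y\in G$, $a\in A$ and $\bar n\in\overline N$,
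$$H_\lambda(g\cdot z,y)=H_\lambda(z,g^{-1}y),\qquad H_\lambda(z,ya\bar n)=a^{\lambda+\rho}H_\lambda(z,y).$$
Put $H(y)=\mathbf a(y)^{\operatorname{Re}\lambda+\rho}$. Since $K$ is compact,
$$|H_\lambda(z,y)|=|H_\lambda(z,\mathbf k(y))|\,H(y)\le C_\omega H(y)\qquad(z\in\omega).\tag{13}$$

Taking $z=u^{-1}\cdot o$ gives $H(uy)\le CH(y)$ for $u\in B$. Since $B=B^{-1}$, it follows that $H(y)\le C\int_{By}H$. As $H$ is integrable on $N$, it is bounded and vanishes at infinity there.

Next, $\mathbf a(y)^{-4\rho}=\|\mathrm{Ad}(y)\xi\|^2$, where $\xi$ is a unit vector in $\bigwedge^D\overline{\mathfrak n}\subset\bigwedge^D\mathfrak g$ for a $K$-invariant inner product. This is a positive polynomial on $N$. It tends to infinity, by the previous paragraph with $\lambda=\rho$. By the Tarski–Seidenberg theorem [Hö, Appendix A.2], it is at least $c(1+|y|)^\beta$ for some $\beta>0$.

For small $\eta>0$, the parameter $\operatorname{Re}\lambda-4\eta\rho$ is still positive. Therefore
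$$\int_NH(y)(1+|y|)^{\beta\eta}\,dy\le C\,\mathbf c(\operatorname{Re}\lambda-4\eta\rho)<\infty .$$
So $H$ satisfies the hypotheses of Proposition 9.

### Proof of Theorem 1(a) and (b)

A change of variables gives
$$a^{\lambda-\rho}\,\mathcal P_\lambda f(xa\cdot z)=\int_Nf(xaya^{-1})\,H_\lambda(z,y)\,dy.\tag{14}$$
Every $a\in A$ equals $a_ma'$ with $a'$ in a fixed compact set. Absorbing $a'$ into a larger $\omega$ and using (13), we get $\mathcal P^*f\le C\mathcal M^H_{\{1,\dots,r\}}f$. Proposition 9 gives (a).

For $f\in C_c(N)$, statement (b) follows from (13), (14) and dominated convergence. For general $f$, choose $f_n\in C_c(N)$ with $\int\Phi_{r-1}(|f-f_n|)\to0$. Then
$$\limsup_{a\to\infty}\ \sup_{z\in\omega}\big|a^{\lambda-\rho}\mathcal P_\lambda f(xa\cdot z)-f(x)e_\lambda(z)\big|\le\mathcal P^*(f-f_n)(x)+C|f(x)-f_n(x)|.$$
By (a), the right side tends to zero in measure. So the left side vanishes almost everywhere. Exhausting $\Xi$ by countably many compact sets proves (b). ∎

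### Other boundary faces

The same proof applies when only some of the simple roots degenerate. Let $\emptyset\ne I\subset\{1,\dots,r\}$ and $A_I=\{a: a^{\alpha_i}=1\text{ for }i\notin I\}$. If $a\in A_I$ and $a^{\alpha_i}\to0$ for all $i\in I$, then $aya^{-1}$ converges for each $y\in N$. Call the limit $\pi_I(y)$.

**Theorem 10.** The operator $\mathcal P^*$, with $a$ restricted to $A_I$, has weak type $\Phi_{|I|-1}$. If $\int\Phi_{|I|-1}(|f|)<\infty$, then in this limit, for almost every $x$ and locally uniformly in $z\in\Xi$,
$$a^{\lambda-\rho}\,\mathcal P_\lambda f(xa\cdot z)\longrightarrow\int_Nf(x\pi_I(y))H_\lambda(z,y)\,dy .$$

*Proof.* The maximal function is at most $C\mathcal M_I^Hf$, so Proposition 9 applies. Convergence for $f\in C_c(N)$ follows from (14). For $z\in\omega$, the limit is dominated by $C_\omega\int|f(x\pi_I(y))|H(y)\,dy$, which is a bounded operator on $L^1(N)$. The approximation argument above therefore applies. ∎

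## 7. Sharpness

Fix $z\in\Xi$, and let $\mathcal T_mf(x)$ denote the expression (14) with $a=a_m$. For $x\in B_{-m}$,
$$\mathcal T_{-m}\chi_B(x)=\int_{(\delta_mx)^{-1}B_m}H_\lambda(z,y)\,dy,\qquad\delta_mx\in B .$$
The kernel is continuous and nowhere zero. Hence there is $j_0\ge0$ such that
$$|\mathcal T_{-m}\chi_B|\ge c\,2^{-Q\cdot m}\quad\text{on }B_{-m}\qquad\text{whenever all }m_i\ge j_0 .\tag{15}$$

Choose one coordinate $y_{(i)}$ of each degree $e_i$, and put
$$B^\circ=\{y\in B:|y_{(i)}|>1/2\text{ for }i=1,\dots,r\}.$$
The sets $\delta_{-m}B^\circ\subset B_{-m}$ are pairwise disjoint and have measure $2^{Q\cdot m-r}|B|$.

### Proof of Theorem 1(d)

Take $z\in\omega$. By (15),
$$\|\mathcal P^*\chi_B\|_p^p\ge c\sum_{m_1,\dots,m_r\ge j_0}2^{-(p-1)Q\cdot m}\ge c\,(p-1)^{-r}.$$
Conversely, $\mathcal P^*$ is bounded on $L^\infty$, so the integral in (a) may be restricted to $\{|f|>ct\}$. Integrating the distribution function gives
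$$\|\mathcal P^*f\|_p^p\le C\|f\|_p^p\int_c^\infty\Phi_{r-1}(s)s^{-p-1}\,ds\le C(p-1)^{-r}\|f\|_p^p .$$
Finally, $(p-1)^{-r/p}$ is comparable to $(p-1)^{-r}$ for $1<p\le2$. ∎

### Proof of Theorem 1(c)

We adapt the construction of Saks [Sa], adding random signs because the kernel is complex. Take $z=o$. For a large integer $L$, put
$$\Gamma_L=\{m:\ m_i\ge j_0\text{ for all }i,\ \ L\le Q\cdot m<L+Q_1\},\qquad\mathcal Y_L=\bigcup_{m\in\Gamma_L}B_{-m}.$$
Then $\#\Gamma_L\ge cL^{r-1}$. So $\mathcal Y_L$ is a compact set containing $B$, and $|\mathcal Y_L|\ge cL^{r-1}2^L$.

Every bounded open set is, up to a null set, a countable disjoint union of sets $x\delta_{j\mathbf1}\mathcal Y_L$ with $j$ above any prescribed bound. Indeed, a maximal packing by small homogeneous balls gives finitely many disjoint copies filling a proportion of the open set that depends only on $L$. One then repeats the construction in the open remainder.

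Let $L_1<L_2<\cdots$ be chosen below. Decompose the ball $O_n$ in this way into sets $x_{n,k}\delta_{j_{n,k}\mathbf1}\mathcal Y_{L_n}$, with $j_{n,k}-m_i\ge n$ for all $m\in\Gamma_{L_n}$ and all $i$. Put
$$t_n=n2^{L_n},\qquad G_{n,k}=x_{n,k}B_{j_{n,k}\mathbf1},\qquad G_n=\bigcup_kG_{n,k}.$$
The last union is disjoint, and $|G_n|\le Cn^D2^{-L_n}L_n^{1-r}$. Since $r\ge2$ and $\Psi(t)=o(t\log^{r-1}t)$, we can choose $L_n$ so that
$$(\Psi(2t_n)+t_n)\,|G_n|\le2^{-n}.$$

With independent random signs, define
$$f=\sum_{n,k}\pm\,t_n\chi_{G_{n,k}}.$$
The series converges absolutely in $L^1$. Almost every $x$ lies in only finitely many $G_n$. Since $t_{n+1}\ge2t_n$, we have $|f(x)|\le2t_n$ for the largest such $n$. Thus $\int\Psi(|f|)<\infty$ for every choice of signs.

For almost every $x$ and all large $n$, (15) and rescaling give $k$ and $m(n)\in\mathbb Z^r$, with all entries of $m(n)$ at least $n$, such that
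$$|\mathcal T_{m(n)}(t_n\chi_{G_{n,k}})(x)|\ge cn .$$
Conditioning on the other signs shows that $|\mathcal T_{m(n)}f(x)|\ge cn$ with probability at least $1/2$. So the event
$$\limsup_{\min_i m_i\to\infty}|\mathcal T_mf(x)|=\infty$$
has probability at least $1/2$.

Changing finitely many signs changes $\mathcal T_mf(x)$ by an amount bounded uniformly in $m$. By Kolmogorov's zero–one law, the event has probability one. By Fubini's theorem, some choice of signs works for almost every $x$. ∎

## 8. Proof of Corollary 2

We use the standard formula $\int_{K/M}F=\int_NF(\mathbf k(y))\,\mathbf a(y)^{2\rho}\,dy$ from [He, Ch. I, §5]. It gives
$$u=\mathcal P_\lambda f,\qquad f(y)=F(\mathbf k(y))\,\mathbf a(y)^{\rho-\lambda}.$$
The convergence statement is linear in $F$ and invariant under left translation by $K$. Finitely many $K$-translates of a compact subset of $N$ cover $K/M$. We may therefore assume that $f$ has compact support, and then $\int\Phi_{r-1}(|f|)<\infty$.

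Let $x=k\,\mathbf a(x)\bar n$ be a point at which Theorem 1(b) holds. Then
$$ka\cdot z=xa\cdot\big((a^{-1}\bar n^{-1}a)\,\mathbf a(x)^{-1}\cdot z\big),$$
and $a^{-1}\bar n^{-1}a\to e$ as $a\to\infty$. Hence, locally uniformly in $z$,
$$a^{\lambda-\rho}u(ka\cdot z)\longrightarrow f(x)\,e_\lambda(\mathbf a(x)^{-1}\cdot z)=F(k)\,e_\lambda(z).$$
Since $M$ centralizes $A$ and preserves $e_\lambda$, the same holds at every point of $kM$. This proves the convergence statement.

For $\lambda=\rho$, take $f$ from Theorem 1(c) and put $F(\mathbf k(y)M)=f(y)$. The weight $\mathbf a(y)^{2\rho}$ is bounded, so $F$ and $\Psi(|F|)$ are integrable. As $a\to\infty$, the points
$$xa\cdot o=ka\cdot\big(\mathbf a(x)(a^{-1}\bar na)\cdot o\big)$$
approach $kM$ admissibly, and $\limsup|u(xa\cdot o)|=\infty$ for almost every $x$. ∎
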